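# Every DiPerna–Lions solution of the periodic Boltzmann equation converges to a Maxwellian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every DiPerna–Lions solution of the Boltzmann equation on the three-dimensional torus converges in $L^1$, as $t\to\infty$, to a single global Maxwellian. The result covers hard spheres, cutoff hard potentials and cutoff Maxwell molecules. The data need only have finite mass, energy and entropy, and no further bound on the solution is assumed. In this generality, convergence was known only along subsequences. The proof shows that a truncated entropy, which is continuous in $L^1$, can increase by at most a constant times the entropy produced.

## 1. Introduction

Villani's notes [V] treat the "$L^1$ problem" for the linear kinetic Fokker–Planck equation on a compact manifold: convergence to equilibrium from data with no regularity. He presents that equation as a preparation for nonlinear collisional models. We address the $L^1$ convergence problem for the Boltzmann equation itself, on $\mathbb T^3=\mathbb R^3/\mathbb Z^3$:
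$$\partial_tf+v\cdot\nabla_xf=Q,\qquad Q(v)=\int_{\mathbb R^3}\int_{S^2}K\,(a'-a)\,d\sigma\,dw .$$
Here
$$a=f(v)f(w),\qquad a'=f(v')f(w'),\qquad v',w'=\frac{v+w}2\pm\frac{|v-w|}2\sigma .$$
Throughout, the kernel is
$$K=|v-w|^\gamma\, b\Big(\sigma\cdot\frac{v-w}{|v-w|}\Big),\qquad 0\le\gamma\le1,$$
where $b\in L^1(-1,1)$ is positive a.e. and bounded below by a positive constant on $[-\frac12,\frac12]$. Hard spheres correspond to $\gamma=1$ and $b$ constant.

Write $z=(t,x)$, $\langle v\rangle=(1+|v|^2)^{1/2}$ and $H(f)=\iint f\log f$. The entropy production is described by
$$h=(a-a')\log\frac a{a'},\qquad d(z,v)=\iint K h\,d\sigma\,dw,\qquad D(z)=\int d(z,v)\,dv .$$

Let $f^{\rm in}\ge0$ satisfy $\iint f^{\rm in}(1+|v|^2+|\log f^{\rm in}|)<\infty$. A *DiPerna–Lions solution* is a nonnegative renormalized solution $f\in C([0,\infty);L^1)$ with this datum which conserves total mass and momentum and satisfies
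$$\iint f(t)|v|^2\le\iint f^{\rm in}|v|^2,\qquad H(f(t))+\frac14\int_0^t\!\!\int D\le H(f^{\rm in}).$$
Such solutions exist for all such data [DL1, DL2, BGL]. After a Galilean transformation and a rescaling of $f$ and $b$, we may assume that the mass is $1$ and the momentum is $0$. Put
$$3T_0=\iint f^{\rm in}|v|^2,\qquad M_T(v)=(2\pi T)^{-3/2}e^{-|v|^2/2T}.$$

### Previous results

The best general result is due to Arkeryd [A] and Lions [Li]. Desvillettes [D] proved a version with weak convergence.

**Theorem A** ([Li]). *Let $f$ be a DiPerna–Lions solution. Every sequence $t_n\to\infty$ has a subsequence along which $f(t_n+\cdot)$ converges in $L^1([0,1]\times\mathbb T^3\times\mathbb R^3)$ to a Maxwellian independent of $t$ and $x$.*

This allows the temperature to oscillate forever. As Andréasson's survey [An] puts it, "it is not known whether the limit is unique or depends on the sequence". The question does not arise when a diffusely reflecting wall prescribes the temperature [AN].

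On the torus, convergence of the whole trajectory is known in perturbative regimes, and for large data under unproved uniform bounds on the solution.

- Desvillettes and Villani [DV] obtained almost exponential convergence from uniform smoothness, decay and positivity. Gualdani, Mischler and Mouhot [GMM] made the rate exponential.
- He, Jiang, Kim, Lee and Park [HJKLP] recently reduced the hypothesis to a uniform weighted $L^1_vL^\infty_x$ bound. They list unconditional convergence to equilibrium among the central open problems.
- Lee [Le] obtained constructive rates under uniform pointwise upper and lower bounds.

### New results

**Theorem 1.** *For every DiPerna–Lions solution $f$ there is a number $T_\infty>0$ such that*
$$\lim_{t\to\infty}\|f(t)-M_{T_\infty}\|_{L^1(\mathbb T^3\times\mathbb R^3)}=0 .$$
*It satisfies $T_0\exp\big(-\tfrac23[H(f^{\rm in})-H(M_{T_0})]\big)\le T_\infty\le T_0$. Moreover, for every $\zeta>0$,*
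$$\int_0^\infty\big|\{x:\ \|f(t,x,\cdot)-M_{T_\infty}\|_{L^1(\mathbb R^3)}>\zeta\}\big|\,dt<\infty. \tag{1.1}$$

The theorem applies to every solution, however it was constructed. This matters because non-uniqueness has recently been announced for hard spheres [O].

We do not prove that $T_\infty=T_0$, and we give no rate in $L^1$. Conservation of energy is not known for general DiPerna–Lions solutions. If $f$ does conserve energy, Theorem 1 gives $T_\infty=T_0$ as soon as $|v|^2f(t_n)$ is tight along one sequence $t_n\to\infty$.

The obstacle to Theorem 1 is that neither energy nor entropy passes to the limit in Theorem A. A vanishing amount of very fast or very dense gas can store a fixed amount of either, and might exchange it with the rest of the gas indefinitely. We use a functional that does not see such gas. For a large constant $A$, put
$$\overline M(v)=A\langle v\rangle^{-24},\qquad \Psi(s)=s\log\frac sA-s,\qquad \Phi(f)=\iint\Psi\big(\min(f,\overline M)\big)\,dx\,dv .$$
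By dominated convergence, $\Phi$ is bounded and continuous on the nonnegative functions in $L^1$.

Let $\Omega=[0,1]\times\mathbb T^3$. A *mild solution* on $\Omega$ is a function $f\ge0$ such that, along almost every characteristic, the gain and loss terms are integrable and $f$ is absolutely continuous with derivative $Q$. Renormalized solutions are mild [DL1].

Given a Maxwellian $M$ and $\beta>0$, put $\tau(v)=\beta\langle v\rangle^{-1/4}$ and define the *bad set*
$$\mathcal B=\bigcup_{R=1,2,4,\dots}\mathcal B_R,\qquad \mathcal B_R=\Big\{z\in\Omega:\ \big|\{v\in B_R:|f(z,v)-M(v)|>\tau(v)\}\big|\ge\beta R^3\Big\},$$
where $B_R=B(0,R)$.

**Theorem 2.** *Fix $E>0$ and $0<T_-\le T_+$. There are $A\ge1$ and $\beta_0>0$, with $M_T\le A\langle v\rangle^{-30}$ for all $T\in[T_-,T_+]$, such that for each $\beta\in(0,\beta_0]$ there are $C,\delta>0$ with the following property. Let $f$ be a mild solution on $\Omega$, let $M=M_T$ with $T\in[T_-,T_+]$, and put $\mathcal D=\int_\Omega D$. If*
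$$\iint f\langle v\rangle^2\,dz\,dv\le E,\qquad \iint|f-M|\,dz\,dv+\mathcal D\le\delta,$$
*then*
$$|\mathcal B|\le\mathcal D^{13/10}\qquad\text{and}\qquad\Phi(f(1))\le\Phi(f(0))+C\,\mathcal D .$$

It is essential that the last error is linear in $\mathcal D$. Even $\mathcal D\log(1/\mathcal D)$ need not be summable over successive time intervals.

### Method

A change of $f$ along a characteristic produces a definite amount of entropy, unless the characteristic passes through optically thick gas that is nearly in local equilibrium. We show that this exception is rare, in three steps.

1. Dense gas that produces little entropy must be dense on a fixed fraction of a ball of velocities (Lemma 5).
2. Its shadow in any direction is therefore controlled by the measure of the characteristics on which $f$ becomes large (Lemma 3).
3. Those characteristics produce much entropy unless they meet still denser gas. This gives an induction on density levels (Section 5). It closes because families of lines can focus only on sets of superlinearly small volume (Section 6).

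Several tools are classical. Lemma 3 rests on $L^2$ velocity averaging [GLPS]. Lemma 4 is a form of Carleman's representation [C]. The spreading effect of iterated collisions is familiar from [C, PW]. Truncated balance laws and the splitting (2.1) are used in hydrodynamic limits [BGL, GS]. Closing a level-set estimate by a superlinear gain is De Giorgi's idea.

## 2. Theorem 2 implies Theorem 1

**Lines.** A *line* is a pair $\ell=(y,v)\in\mathbb T^3\times\mathbb R^3$. We write $\int_\ell g=\int_0^1g(t,y+tv,v)\,dt$, so that $\int(\int_\ell g)\,d\ell=\iint g\,dz\,dv$. We identify a set $G$ of lines with the set of pairs $(z,v)$ lying on them, and write $G(v)=\{y:(y,v)\in G\}$. Null sets of lines are ignored.

**Two inequalities.** We have
$$|a-a'|\le sa+h/s\quad(0<s\le1),\tag{2.1}$$
$$(a'-a)x\le h+ae^x\quad(x\ge0).\tag{2.2}$$
For (2.1), put $q=|\sqrt a-\sqrt{a'}|$ and use $|a-a'|\le q^2+2q\sqrt a$ and $4q^2\le h$. For (2.2), assume $a'>a>0$ and use $x\le\log(a'/a)+ae^x/a'$.

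Let $\nu(z,v)=\int|v-w|^\gamma f(z,w)\,dw$. The loss term is a constant multiple of $f\nu$. By (2.1) and the energy bound,
$$|Q|\lesssim d/s+sf\nu\quad(0<s\le1),\qquad\int_\Omega\nu\,dz\lesssim\langle v\rangle.\tag{2.3}$$

**Proof of Theorem 1.** The convergence in Theorem A is uniform in $t\in[0,1]$ with values in $L^1$. Indeed, the entropy produced on $[t_n,t_n+1]$ tends to zero. By (2.3), letting first $n\to\infty$ and then $s\to0$, the oscillation of $\log(1+f(t_n+\cdot))$ along lines tends to zero in $L^1(\mathbb T^3\times B_R)$ for each $R$. This gives local convergence in measure, uniformly in $t$. The energy and entropy bounds upgrade it to $L^1$ convergence.

Every limit has mass $1$ and momentum $0$, so it equals some $M_T$. We have $H(M_T)=-\frac32\log(2\pi eT)$. Lower semicontinuity of energy and entropy therefore places $T$ in the interval $[T_-,T_+]$ stated in Theorem 1. Hence there are $T_n\in[T_-,T_+]$ with
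$$\sup_{n\le t\le n+1}\|f(t)-M_{T_n}\|_{L^1}\to0 .$$

Let $\mathcal D_n=\int_n^{n+1}\!\int D$, so that $\sum\mathcal D_n<\infty$. For large $n$, Theorem 2 gives
$$\Phi(f(n+1))\le\Phi(f(n))+C\mathcal D_n .$$
Since $\Phi$ is bounded, $\Phi(f(n))$ converges. By continuity, its limit equals
$$\Phi(M_T)=-\tfrac32\log(2\pi eT)-1-\log A$$
for every limit point $T$ of $(T_n)$. This determines $T$. So $T_n\to T_\infty$ and $f(t)\to M_{T_\infty}$.

For (1.1) we also use Lemma 6 below. At a point outside the bad set of the $n$-th time interval, it gives, for every dyadic $R\ge1$,
$$\|f(z,\cdot)-M_{T_n}\|_{L^1}\le CD(z)+\int_{|v|>R}A\langle v\rangle^{-30}dv+\beta|B_R|+A\beta R^3 .$$
Choose $R$ and then $\beta$ so that the last three terms add up to at most $\zeta/2$. For large $n$, the contribution of $[n,n+1]$ to (1.1) is then at most $\mathcal D_n^{13/10}+C\mathcal D_n/\zeta$, which is summable. ∎

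The rest of the paper proves Theorem 2. We fix
$$\alpha=10^{-4},\qquad\kappa=10^{-5},\qquad\theta=10^{-15}.$$

## 3. Lines and collisions

**Lemma 3 (focusing).** *Let $G$ be a set of lines with velocities in $B(u,r)$. Put $g=r^{-3}|G|$ and, for a constant $c>0$,*
$$X=\big\{z\in\Omega:\ |\{v:(z,v)\in G\}|\ge cr^3\big\}.$$
*With constants depending only on $c$ and $\theta$:*

*(a) If $r\ge1$, then $|X|\lesssim g^{4/3}$.*

*(b) For every $w\in\mathbb R^3$,*
$$\int_{\mathbb T^3}\Big(\int_0^11_X(t,y+tw)\,dt\Big)^\theta dy\lesssim\Big(1+\frac{|w-u|}r\Big)g .$$

*Proof.* For $t\in\mathbb R$ put $\varrho(t,y)=r^{-3}\int1_G(y+t(w-v),v)\,dv$. Then $\varrho(t,y)\ge c$ whenever $(t,y+tw)\in X$. By Cauchy–Schwarz, $\sup_t\|\varrho(t)\|_{L^2}^2\lesssim g$.

The zeroth Fourier coefficient of $\varrho$ in $y$ is constant in time. For $k\ne0$, slice $B(u,r)$ by the planes $k\cdot(w-v)=\xi$. This gives $\hat\varrho(t,k)=\int e^{2\pi it\xi}m_k(\xi)\,d\xi$, with $m_k$ supported in $|\xi|\le|k|(r+|w-u|)$. Each slice has area at most $\pi r^2$, so
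$$\int|m_k|^2d\xi\le\frac{\pi}{r^4|k|}\int|\widehat{1_G}(k,v)|^2dv .$$
By Plancherel's theorem,
$$\int_{\mathbb T^3}\|\varrho(\cdot,y)\|_{H^{1/2}(0,1)}^2dy\lesssim\Big(1+\frac{|w-u|}r\Big)g,\qquad\int_0^1\|\varrho(t)\|^2_{H^{1/2}(\mathbb T^3)}dt\lesssim\Big(1+\frac1r\Big)g .$$
The first bound and the embedding $H^{1/2}(0,1)\subset L^{2/\theta}(0,1)$ give (b). For $r\ge1$, the second controls $\varrho$ in $L^2_tL^3_y$. Interpolating with $L^\infty_tL^2_y$ gives $\|\varrho\|^2_{L^{8/3}(\Omega)}\lesssim g$, which proves (a). ∎

For a collision between $v$ and $w$, let $\mathbb E_\sigma$ denote the uniform average over the band $|\sigma\cdot(v-w)|\le\frac12|v-w|$. On this band $K\gtrsim|v-w|^\gamma$, and $v'$ and $w'$ have the same law. If $v=0$, then
$$v'=(w\cdot\omega)\omega,\quad\text{where }\omega\in S^2\text{ has density }\tfrac2\pi(\hat w\cdot\omega)\,1_{\{1/2\le\hat w\cdot\omega\le\sqrt3/2\}},\quad\hat w=\frac w{|w|}.\tag{3.1}$$

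**Lemma 4.** *Let $v\in\mathbb R^3$ and $r>0$, and let $B$ be a ball of radius $\rho$. For every $\varphi\ge0$,*
$$\int_{B\setminus B(v,r)}\mathbb E_\sigma[\varphi(v')+\varphi(w')]\,dw\lesssim\frac{\rho^2}{r^2}\int\varphi .$$

*Proof.* Take $v=0$ and use (3.1). For fixed $\omega$, slice $B$ by the planes $w\cdot\omega=s$, where $s\ge r/2$. The left side is then at most
$$C\rho^2\int_{S^2}\int_{r/2}^\infty\varphi(s\omega)\,ds\,d\omega=C\rho^2\int_{|u|\ge r/2}\varphi(u)|u|^{-2}du .\qquad∎$$

Now fix $z$. Consider a pair $v\ne w$ with $f(v),f(w)>0$. Let $r=|v-w|$, and let $f_{\max}$ and $f_{\min}$ be the larger and the smaller of the two values. Put
$$U(v,w)=\big\{u\in B(v,r)\cup B(w,r):\ f(u)\ge e^{-1}f_{\max}^{1-\theta}f_{\min}^\theta\big\}.$$
Call the pair *thermal* if $|U(v,w)|\ge\eta r^3$, where $\eta$ is the constant of the next lemma. Define
$$p(z,v)=\int_{\{w:\ (v,w)\text{ not thermal}\}}|v-w|^\gamma f(v)f(w)\Big(1+\Big|\log\frac{f(v)}{f(w)}\Big|\Big)dw .$$
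Pairs with $f(v)f(w)=0$ are omitted.

**Lemma 5.** *There is $\eta=\eta(\theta)\in(0,1)$ such that, for every $f\ge0$,*
$$\int p(z,v)\,dv\lesssim D(z).$$
*The constant depends only on $\theta$ and the kernel.*

*Proof.* Fix an integer $k\ge2$ with $2^{-k}\le\theta/2$. Given $v$ and $w_0$, define the *free chain* as follows. Collide $v$ with $w_j$, with $\sigma_j$ uniform in the band, and let $w_{j+1}$ be the outgoing velocity $v'$. The velocity $v$ stays the same at every step. We need two facts.

First, each step commutes with rotations and dilations about $v$, and multiplies $|w_j-v|$ by an independent factor in $[\frac12,\frac{\sqrt3}2]$. Hence, for $\varphi\ge0$,
$$\int\mathbb E\varphi(w_j)\,dw_0\le8^j\int\varphi.\tag{3.2}$$

Second, the law of $w_k$ is absolutely continuous. It suffices to check this for $w_2$, with $v=0$. By (3.1),
$$w_2=(w_0\cdot\omega_1)(\omega_1\cdot\omega_2)\,\omega_2,$$
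where $(\omega_1,\omega_2)$ has a density on $S^2\times S^2$. For fixed $\omega_2$, the scalar factor is a nonconstant real-analytic function of $\omega_1$, so its preimages of null sets are null. Polar coordinates give the claim. By rotation and dilation invariance, there is therefore $\eta\in(0,1)$ such that
$$|U|<\eta|v-w_0|^3\quad\Longrightarrow\quad\mathbb P(w_k\in U)\le2^{-k-1}.\tag{3.3}$$

Let $(v,w_0)$ be non-thermal, with $f(v)\ge f(w_0)$. Define the *greedy chain* by replacing $\sigma_j$ with $-\sigma_j$ when necessary, so that $w_{j+1}$ is the outgoing velocity with the larger value of $f$. The law of its first $k$ steps is at most $2^k$ times that of the free chain.

Put $l_j=\log(f(v)/f(w_j))$ and $\Delta=1+\theta l_0/2$. Call a step *balanced* if its collision satisfies $a'\ge e^{-\Delta}a$. At a balanced step $f(w_{j+1})\ge\sqrt{a'}$ gives
$$l_{j+1}\le(l_j+\Delta)/2 .$$
If all $k$ steps are balanced, then $l_k\le2^{-k}l_0+\Delta\le1+\theta l_0$, so $w_k\in U(v,w_0)$. By (3.3), this has probability at most $\frac12$.

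Otherwise, let $j$ be the first unbalanced step. Then $l_j\le\max(l_0,\Delta)\le l_0+1$. The value $h_j$ of $h$ at this collision therefore satisfies
$$h_j\ge(1-e^{-1})f(v)f(w_j)\Delta\gtrsim f(v)f(w_0)(1+l_0).$$
Consequently
$$|v-w_0|^\gamma f(v)f(w_0)(1+l_0)\lesssim\sum_{j<k}\mathbb E_{\rm free}\big[|v-w_j|^\gamma h_j\big].$$
By (3.2), the integral of the right side over all $w_0$ is $\lesssim d(z,v)$. Integrate in $v$, and use symmetry for the pairs with $f(v)<f(w_0)$. ∎

## 4. Good points and opaque lines

Assume the hypotheses of Theorem 2. Put
$$c_0=\tfrac12\min\{M_T(v):|v|\le1,\ T_-\le T\le T_+\},\qquad\eta_0=10^{-7}\eta,\qquad\beta_0=\min(c_0,\eta_0).$$
Let $\underline M=A\langle v\rangle^{-30}$. Points of $\Omega\setminus\mathcal B$ are called *good*. We will use the sets
$$S(v)=\{w\in B_1:|v-w|\ge\langle v\rangle/8\},$$
which have measure at least $\frac78|B_1|$.

**Lemma 6.** *If $A$ is large enough, independently of $\beta\le\beta_0$, then at every good point*
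$$\int_{\{f\ge\underline M\}}f\,\langle v\rangle^\gamma(1+|\log f|)\,dv\lesssim D(z).$$
*In particular, $\nu(z,v)\lesssim\langle v\rangle(1+D(z))$ at good points.*

*Proof.* Let $f(v)\ge\underline M(v)$. Since $z\notin\mathcal B_1$, there is a subset of $S(v)$ of measure at least $1$ on which $c_0\le f(w)\le C$. By Lemma 5, it suffices to show that $(v,w)$ is non-thermal for every such $w$.

Suppose that it is thermal. Then $U(v,w)\subset B_{5\langle v\rangle}$ has measure at least $\eta(\langle v\rangle/8)^3$, and on it
$$f(u)\ge e^{-1}f(w)^{1-\theta}f(v)^\theta\ge cA^\theta\langle v\rangle^{-30\theta}.$$
On at least half of $U(v,w)$ we have $|u|\ge c\langle v\rangle$, and hence $M(u)+\tau(u)\le C\langle v\rangle^{-1/4}$. The constants $c,C$ do not depend on $A$ or $\beta$. For large $A$, it follows that $f>M+\tau$ on this half. Then $z\in\mathcal B_R$ for the dyadic $R\in[5\langle v\rangle,10\langle v\rangle)$, a contradiction. ∎

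Fix such an $A$, large enough also that $M_T\le\underline M$ for all $T\in[T_-,T_+]$. From now on, constants may depend on the kernel and on $E,T_\pm,A,\beta$.

For an arbitrary $\varepsilon_0\in(0,\delta)$, put
$$\varepsilon=\max\big(\mathcal D,\ |\mathcal B|^{10/13},\ \varepsilon_0\big),\qquad\lambda_0=\varepsilon^{-\kappa}.\tag{4.1}$$
On $\mathcal B$ we have $\|f(z,\cdot)-M\|_{L^1}\gtrsim1$, so $|\mathcal B|\lesssim\delta$. Thus $\varepsilon$ is as small as we wish when $\delta$ is small, and we use this without further comment. By (4.1) and Lemma 5,
$$\iint(d+p)\,dz\,dv\lesssim\varepsilon,\qquad|\mathcal B|\le\varepsilon^{1.3}.\tag{4.2}$$

### Walls

Put $W(v)=\langle v\rangle^{-3}$, and let $d\mu=W\,d\ell$ on lines. For $\lambda\ge\lambda_0$, let $F_\lambda(v)=\lambda\langle v\rangle^{-1/2}$ and define three sets.

- The set $G_\lambda$ of *high lines* consists of the lines on which $f\ge F_\lambda$ at some time.
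- The *wall* $\mathcal W_\lambda$ consists of the pairs $(z,v)$ such that, for some dyadic $r\in[\varepsilon,\varepsilon^{-4}]$,
$$|\{u\in B(v,r):f(z,u)\ge F_\lambda(u)\}|\ge\eta_0r^3 .$$
- The set $\mathcal O_\lambda$ of *opaque lines* consists of the lines with $\int_\ell1_{\mathcal W_{\lambda'}}\ge\varepsilon^{20}\lambda'^{-3}$ for some $\lambda'\in\{\lambda,2\lambda,4\lambda,\dots\}$.

Apply Lemma 3(b), in direction $v$, to the lines of $G_\lambda$ with velocities in $B(v,r)$. Summing over $r$ gives
$$\int\Big(\int_\ell1_{\mathcal W_\lambda}\Big)^\theta d\mu\lesssim\sum_r\int W(v)\,r^{-3}\int_{B(v,r)}|G_\lambda(u)|\,du\,dv\lesssim\log^2(1/\varepsilon)\,\mu(G_\lambda).$$
Here we used $r^{-3}\int_{B(u,r)}W\lesssim W(u)\log(2+r)$, which follows by treating $r\le\langle u\rangle/2$ and $r>\langle u\rangle/2$ separately. By Chebyshev's inequality,
$$\mu(\mathcal O_\lambda)\lesssim\varepsilon^{-21\theta}\sum_{j\ge0}(2^j\lambda)^{3\theta}\mu(G_{2^j\lambda}).\tag{4.3}$$

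We will detect walls by the following observation.

**(W)** *Let $\varepsilon\le r\le2\varepsilon^{-3}$. Suppose that $f(z,\cdot)\ge m$ on a subset of $B(v,2r)$ of measure at least $\eta r^3/8$. Then $(z,v)\in\mathcal W_\lambda$ whenever $\lambda_0\le\lambda\le c\,m(\langle v\rangle+r)^{1/2}$.*

Indeed, on half of the subset $|u|\gtrsim r$. There $\langle v\rangle+r\le\langle u\rangle+3r\lesssim\langle u\rangle$, so $f(u)\ge F_\lambda(u)$. Now use the dyadic radius in $[2r,4r)$.

### Classifying collision partners

Call $(z,v)$ a *test particle* if $|v|\le\varepsilon^{-2}$ and $f(z,v)\ge\varepsilon^{15}$. The *height* of a partner $w$ is
$$\operatorname{ht}(v,w)=\max(f(v),f(w))\,\big(\langle v\rangle+|v-w|\big)^{1/2}.$$
At level $\lambda\ge\lambda_0$, a partner $w$ of a test particle is called

- *low* if $\operatorname{ht}(v,w)\le\lambda^{1+\alpha}$;
- *negligible* if $|v-w|<\varepsilon$, or $|w|>\varepsilon^{-3}$, or $f(w)<\varepsilon^{15}$;
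- *discarded* if it is negligible, or if it is thermal and not low.

Let $\nu_\lambda^{\rm low}$ and $\nu_\lambda^{\rm dis}$ be the contributions to $\nu$ of the low and the discarded partners. Set both to zero if $(z,v)$ is not a test particle.

Every partner is low, discarded or non-thermal. Apply (2.1) with parameter $s$ to the low partners and with parameter $1$ to the others. For test particles and $0<s\le1$, this gives
$$|Q|\lesssim d/s+p+f\nu_\lambda^{\rm dis}+sf\nu_\lambda^{\rm low}.\tag{4.4}$$

**Lemma 7.** *For every $\lambda\ge\lambda_0$,*
$$\int_{\ell\notin\mathcal O_\lambda}\Big(\int_\ell\nu_\lambda^{\rm dis}\Big)d\mu\lesssim\varepsilon^2 .$$

*Proof.* The integral of $W$ over $|v|\le\varepsilon^{-2}$ is $O(\log(1/\varepsilon))$. The three kinds of negligible partners each contribute $O(\varepsilon^3\log(1/\varepsilon))$. This follows respectively from the mass bound, the energy bound, and the estimate
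$$\int_{|w|\le\varepsilon^{-3}}|v-w|^\gamma dw\lesssim\varepsilon^{-12}.\tag{4.5}$$

Any other discarded partner is thermal, and satisfies $\lambda'^{1+\alpha}<\operatorname{ht}\le(2\lambda')^{1+\alpha}$ for some $\lambda'=2^j\lambda$, $j\ge0$. Put $m=e^{-1}f_{\max}^{1-\theta}f_{\min}^\theta$ and $r=|v-w|$. Then
$$m(\langle v\rangle+r)^{1/2}\ge e^{-1}\varepsilon^{15\theta}\operatorname{ht}^{1-\theta}\ge e^{-1}\varepsilon^{15\theta-\kappa\alpha/2}\lambda'.$$
The exponent of $\varepsilon$ is negative, so (W) gives $(z,v)\in\mathcal W_{\lambda'}$. By (4.5), these partners contribute at most $C\lambda'^2\varepsilon^{-12}1_{\mathcal W_{\lambda'}}$ to $\nu$. On a line outside $\mathcal O_\lambda$, the time integrals of these bounds add up to $O(\varepsilon^8)$. ∎

## 5. High lines are rare

**Proposition 8.** *For all $\lambda\ge\lambda_0$ we have $\mu(G_\lambda)\lesssim\varepsilon\lambda^{-\alpha}$. Moreover, $\mu(\mathcal O_{\lambda_0})\lesssim\varepsilon$.*

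*Proof.* Write $F=F_\lambda$. On a line of $G_\lambda$, either $f\ge F/2$ at all times, or $f$ crosses the interval $[F/2,F]$. In the second case
$$F/2\le\int_\ell1_{\{F/2\le f\le F\}}|Q|.\tag{5.1}$$

**Step 1: a crude bound.** Use (2.3) with $s=\lambda^{-1/2}\langle v\rangle^{-7/4}$. Every line of $G_\lambda$ satisfies
$$W\lesssim\int_\ell\Big(\frac{Wf}F+\frac{Wd}{sF}+sW\nu\Big)\lesssim\lambda^{-1/2}\int_\ell\Big(\langle v\rangle^{-3/4}(f+d)+\langle v\rangle^{-15/4}\nu\Big).$$
Hence, for $R\ge0$,
$$\mu(G_\lambda\cap\{|v|\ge R\})\lesssim\lambda^{-1/2}(1+R)^{-3/4}.\tag{5.2}$$
In particular $Z=\sup_{\lambda\ge\lambda_0}\lambda^\alpha\mu(G_\lambda)$ is finite, and $\lambda^\alpha\mu(G_\lambda)\lesssim\varepsilon$ for $\lambda\ge\varepsilon^{-3}$.

From now on let $\lambda\le\varepsilon^{-3}$, and put $\Lambda=\lambda^{1+\alpha}$ and $N=\lambda^{3\alpha}$. By (5.2), lines with $|v|>\varepsilon^{-2}$ contribute $O(\varepsilon^{3/2})$ to $\mu(G_\lambda)$. We therefore restrict to $|v|\le\varepsilon^{-2}$.

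**Step 2: lines that stay high.** We have $F/2\ge\underline M$ and $W/F\le1/\lambda$. By Lemma 6 and (4.2), the lines with $f\ge F/2$ at all times have $\mu$-measure at most
$$\iint W1_{\{f\ge F/2\}}\lesssim\varepsilon/\lambda+\varepsilon^{1.3}\log(1/\varepsilon).$$

**Step 3: opaque lines.** By (4.3),
$$\mu(\mathcal O_\Lambda)\lesssim\varepsilon^{-21\theta}\Lambda^{3\theta-\alpha}Z\le\varepsilon^{\kappa\alpha^2/2-21\theta}\lambda^{-\alpha}Z\le\varepsilon^\theta\lambda^{-\alpha}Z .$$

**Step 4: crossing lines outside $\mathcal O_\Lambda$.** Points with $f\ge F/2$ are test particles. Insert (4.4), at level $\Lambda$ and with $s=\lambda^\alpha W/F\le1$, into (5.1). Multiply by $W/F$ and integrate over the lines. By (4.2) and Lemma 7, their $\mu$-measure is at most a constant times
$$\varepsilon\lambda^{-\alpha}+\varepsilon/\lambda+\varepsilon^2+\lambda^\alpha J,\qquad\text{where }J=\iint\frac{W^2}F\,\nu_\Lambda^{\rm low}\,1_{\{f\ge F/2\}}\,dz\,dv .$$

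A low partner has height at most $\Lambda^{1+\alpha}\le N\lambda$. When $f(v)\ge F(v)/2$, this forces
$$|v-w|\le4N^2\langle v\rangle,\qquad f(w)\le NF(v).$$
Hence we have two bounds, the second valid for every $R\ge1$:
$$\nu_\Lambda^{\rm low}\lesssim N^9F\langle v\rangle^4,\qquad\nu_\Lambda^{\rm low}\lesssim N^2\langle v\rangle\Big(NFR^3+R^{-2}\int f(z,w)|w|^2dw\Big).\tag{5.3}$$

By the first bound, the integrand of $J$ is
$$\lesssim N^9\langle v\rangle^{-2}1_{\{f\ge F/2\}}\lesssim N^9\lambda^{-1}f\,1_{\{f\ge\underline M\}}.$$
So good points contribute $O(N^9\varepsilon/\lambda)$, by Lemma 6.

At bad points, use the first bound in (5.3) for $|v|\le R$ and the second for $|v|>R$. Their contribution is at most a constant times
$$N^9R|\mathcal B|+N^3R^3|\mathcal B|\int_{|v|>R}\langle v\rangle^{-5}dv+N^2R^{-2}\int_{|v|>R}\langle v\rangle^{-9/2}dv\lesssim N^9\big(R\varepsilon^{1.3}+R^{-7/2}\big).$$
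The choice $R=\varepsilon^{-0.29}$ gives $J\lesssim N^9(\varepsilon/\lambda+\varepsilon^{1.01})$.

**Step 5: conclusion.** Adding all contributions,
$$\lambda^\alpha\mu(G_\lambda)\lesssim\varepsilon+\lambda^{29\alpha}\varepsilon^{1.01}+\varepsilon^\theta Z .$$
Since $\lambda^{29\alpha}\le\varepsilon^{-0.0087}$, we obtain $Z\lesssim\varepsilon+\varepsilon^\theta Z$. As $Z$ is finite, $Z\lesssim\varepsilon$. Finally, (4.3) gives $\mu(\mathcal O_{\lambda_0})\lesssim\varepsilon^{1-21\theta}\lambda_0^{3\theta-\alpha}\le\varepsilon$. ∎

From now on partners are classified at level $\lambda_0$, and we write $\mathcal O=\mathcal O_{\lambda_0}$. Low partners then have height at most $\lambda_0^2$.

## 6. The bad set and its shadow

Let $\mathcal O'$ be the set of lines that spend time at least $\varepsilon^{20}$ in $\mathcal B$.

**Proposition 9.** *We have $\varepsilon=\max(\mathcal D,\varepsilon_0)$. Moreover, $|\mathcal O'(v)|\lesssim\langle v\rangle\lambda_0^{40}\varepsilon$ for every $v$.*

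*Proof.* Let $Y=\{z:\|f(z,\cdot)-M\|_{L^1}>\sqrt\delta\}$, so that $|Y|\le\sqrt\delta$. Let $\mathcal P$ be the set of lines that

- have $|v|\le\lambda_0^5$,
- spend at most half of their time in $Y$, and
- satisfy $|f-M|>\tau$ at some time.

On these lines $\tau/4\ge\lambda_0^{-2}$. We first prove, in two steps, that
$$|\mathcal P|\lesssim\lambda_0^{39}\varepsilon.\tag{6.1}$$

**Step 1: lines with $|f-M|\ge\tau/2$ at all times.** Let $z\notin Y$ be a point of such a line. Choose $w$ uniformly in $S(v)$ and $\sigma$ uniformly in the band. By Lemma 4 and Markov's inequality, with probability at least $\frac12$,
$$|f-M|(w)\lesssim\sqrt\delta,\qquad|f-M|(v')+|f-M|(w')\lesssim\sqrt\delta\,\langle v\rangle^{-2}.$$
On this event $f(w)\ge c_0$ and $a'\lesssim1$. Since $M(v)M(w)=M(v')M(w')$, we also have
$$a-a'=(f(v)-M(v))f(w)+O(\sqrt\delta\,\langle v\rangle^{-2}).$$
For small $\delta$ this gives $|a-a'|\gtrsim\tau$, and so
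$$h\ge\frac{(a-a')^2}{a'+|a-a'|}\gtrsim\tau^2 .$$
Therefore $\int_\ell d\gtrsim\lambda_0^{-4}$. These lines have measure $O(\lambda_0^4\varepsilon)$.

**Step 2: the other lines of $\mathcal P$.** On such a line, $f$ crosses either $[M+\tau/2,M+\tau]$ or $[M-\tau,M-\tau/2]$. Taking the upper half of the crossed interval, we see that $f$ crosses an interval of length $\tau/4$ contained in $[\tau/4,C]$.

While $f$ lies in that interval, $(z,v)$ is a test particle. Its low partners satisfy $f(w)\le\lambda_0^2$ and $|v-w|\le\lambda_0^8$, so $\nu_{\lambda_0}^{\rm low}\lesssim\lambda_0^{34}$. With $s=\lambda_0^{-37}$, (4.4) gives
$$\lambda_0^{-2}\lesssim\int_\ell\big(\lambda_0^{37}d+p+\nu_{\lambda_0}^{\rm dis}\big)+\lambda_0^{-3}.$$
Absorb the last term and integrate over the lines outside $\mathcal O$. Lebesgue measure on $\mathcal P$ is at most $C\lambda_0^{15}\mu$. So (4.2), Lemma 7 and the bound $\mu(\mathcal O)\lesssim\varepsilon$ give (6.1).

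**Step 3: focusing.** We claim that for each dyadic $R\ge1$ there is a set $\mathcal P_R$ of lines, with velocities in $B_R$, such that
$$\big|\{v:(z,v)\in\mathcal P_R\}\big|\ge\tfrac12\beta R^3\quad\text{for }z\in\mathcal B_R,\qquad\sum_RR^{-3}|\mathcal P_R|\lesssim\lambda_0^{39}\varepsilon.\tag{6.2}$$

For $R\le\lambda_0^5$, take $\mathcal P_R=\mathcal P\cap\{v\in B_R\}$. Fix $z=(t,x)$. A line through $z$ that spends more than half of its time in $Y$ spends time at least $\frac14$ in $Y\cap\{|t'-t|\ge\frac18\}$. For such $t'$, the map $v\mapsto x+(t'-t)v$ sends Lebesgue measure on $B_R$ to a measure of density $O(R^3)$ on $\mathbb T^3$. So the velocities in $B_R$ of these lines have measure at most $CR^3|Y|\le\frac12\beta R^3$. This proves the first part of (6.2).

For $R>\lambda_0^5$, take $\mathcal P_R=G_{\lambda_0}\cap\{cR\le|v|<R\}$, where $|B_c|=\beta/2$. At these velocities $M<\tau$ and $F_{\lambda_0}\le\tau$. So $|f-M|>\tau$ implies $f\ge F_{\lambda_0}$, and again the first part of (6.2) holds. The annuli have bounded overlap, so
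$$\sum_{R>\lambda_0^5}R^{-3}|\mathcal P_R|\lesssim\mu(G_{\lambda_0})\lesssim\varepsilon .$$
Together with (6.1), this proves (6.2).

Lemma 3(a) now yields
$$|\mathcal B|\le C(\lambda_0^{39}\varepsilon)^{4/3}=C\varepsilon^{4/3-52\kappa}<\varepsilon^{1.3}.$$
Thus the maximum in (4.1) is not attained by $|\mathcal B|^{10/13}$, which is the first assertion. Lemma 3(b), summed over $R$, yields
$$|\mathcal O'(v)|\lesssim\varepsilon^{-20\theta}\langle v\rangle\lambda_0^{39}\varepsilon\le\langle v\rangle\lambda_0^{40}\varepsilon .\qquad∎$$

## 7. The truncated entropy

We prove that
$$\Phi(f(1))-\Phi(f(0))\le C\varepsilon.\tag{7.1}$$
By Proposition 9 and (4.2), Theorem 2 then follows on letting $\varepsilon_0\downarrow0$.

Put $m_0=\lambda_0^{-160}$ and $\chi=\min(m_0,\overline M)^{1/2}$. Then $\chi\lesssim\lambda_0^{-40}\langle v\rangle^{-6}$, so Proposition 9 gives
$$\int_{\mathcal O'}\chi\,\langle v\rangle\,d\ell\lesssim\varepsilon.\tag{7.2}$$
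Define
$$\psi_0=\log(f/A)\,1_{\{0<f<\overline M\}}1_{\mathcal O^c},\qquad\psi=\psi_0\,\big(1-1_{\{f<m_0\}}1_{\mathcal O'}\big).$$
Where $0<f<A$, inequality (2.2) with $x=\frac12\log(A/f(v))$ gives
$$\log(A/f)\,Q\lesssim d+\sqrt f\,\nu.\tag{7.3}$$
Also
$$|\psi_0|f\lesssim\sqrt f\,1_{\{f<\overline M\}}\lesssim\langle v\rangle^{-12}.\tag{7.4}$$
Hence the products of $\psi_0$ with the loss term and with the gain term are both integrable on $\Omega\times\mathbb R^3$. This justifies the chain rule and the symmetrization below.

On a line $\ell$ we have $\psi=\Psi_\ell'(f)$, where $\Psi_\ell(s)=\int_0^s1_{I_\ell}(u)\log(u/A)\,du$ and
$$I_\ell=\emptyset\ \text{ on }\mathcal O,\qquad I_\ell=[m_0,\overline M(v))\ \text{ on }\mathcal O'\setminus\mathcal O,\qquad I_\ell=(0,\overline M(v))\ \text{ otherwise}.$$
In these three cases, $\sup_s|\Psi(\min(s,\overline M))-\Psi_\ell(s)|$ is respectively $O(W)$, $O(\chi)$ and $0$. Proposition 8 and (7.2) therefore give
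$$\Phi(f(1))-\Phi(f(0))\le\iint\psi\,Q\,dz\,dv+C\varepsilon.\tag{7.5}$$

### Good points

By (7.3) and Lemma 6, at a good point
$$\int(\psi-\psi_0)Q\,dv\lesssim D(z)+\int\chi\,\langle v\rangle1_{\mathcal O'}(z,v)\,dv .$$
By (7.2), the integral of this in $z$ is $O(\varepsilon)$. It remains to bound
$$\int\psi_0Q\,dv=\iiint K\,\psi_0(v)(a'-a)\,d\sigma\,dw\,dv .$$

Call a velocity $u$ *irregular* if $f(u)\ge\overline M(u)$ or $(z,u)\in\mathcal O$. Since $D(z)<\infty$ for a.e. $z$, almost every collision has either $a=a'=0$ or $a,a'>0$. Only the latter contribute.

The set of collisions with no irregular velocity among $v,w,v',w'$ is invariant under the collision symmetries. Its contribution is $-\frac14\int Kh\le0$, by Boltzmann's symmetrization.

For the other collisions we use $\psi_0(v)(a'-a)\le|\psi_0(v)|\,a$ and distinguish three cases.

1. If $f(w)\ge\underline M(w)$, the contribution is $O(D(z))$ by (7.4) and Lemma 6.
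2. If $f(w)<\underline M(w)$ and $f(v)\ge\underline M(v)$, it is $O(D(z))$ by Lemma 6, now using the logarithmic factor.
3. If both values are below $\underline M$, then
$$|v-w|^\gamma|\psi_0(v)|\,a\lesssim(\langle v\rangle\langle w\rangle)^{-28}\le(1+|v|^2+|w|^2)^{-14}.$$
The right side and the measure $b\,d\sigma\,dw\,dv$ are invariant under the collision symmetries. So we may take the irregular velocity to be $v$. The contribution is then
$$\lesssim\int\langle v\rangle^{-24}1_{\{v\text{ irregular}\}}\,dv\lesssim D(z)+\int W1_{\mathcal O}(z,v)\,dv,$$
again by Lemma 6.

After integration in $z$, the good points contribute at most $C(\varepsilon+\mu(\mathcal O))\lesssim\varepsilon$ to (7.5).

### Bad points

Since $\psi\le0$, we have $\psi Q\lesssim|\psi|f\nu$. It therefore suffices to prove
$$\int_{\mathcal B}\iint|\psi(z,v)|\,|v-w|^\gamma f(v)f(w)\,dw\,dv\,dz\lesssim\varepsilon.\tag{7.6}$$
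We remove parts of the domain of integration in turn, using (7.4) throughout.

**(i) Points that are not test particles.** If $\psi\ne0$ at such a point, then $f(v)<\varepsilon^{15}$, because $\overline M<\varepsilon^{15}$ for $|v|>\varepsilon^{-2}$. So $|\psi|f\lesssim\varepsilon^{15/4}\langle v\rangle^{-6}$. By (2.3), the contribution is $O(\varepsilon^3)$.

**(ii) Discarded partners.** Since $\psi$ vanishes on $\mathcal O$, these contribute $O(\varepsilon^2)$ by Lemma 7.

**(iii) Non-thermal partners with $f(w)\ge1$.** Here $|\psi|\lesssim1+|\log(f(v)/f(w))|$. The contribution is $\lesssim\iint p\lesssim\varepsilon$.

Every remaining partner is either low, or non-thermal with $f(w)<1$. In both cases $f(w)\le\lambda_0^2$ and $|w|\le\varepsilon^{-3}$. By (4.5), their total contribution to $\nu$ is $O(\varepsilon^{-13})$.

**(iv) Short exposure.** A line outside $\mathcal O'$ spends time less than $\varepsilon^{20}$ in $\mathcal B$. A line outside $\mathcal O$ spends time less than $\varepsilon^{20}$ in $\mathcal W_{\lambda_0}$. At a cost $O(\varepsilon^7)$, we may therefore assume $(z,v)\in\mathcal O'\setminus\mathcal W_{\lambda_0}$. The definition of $\psi$ then gives $m_0\le f(v)<\overline M(v)$, and hence
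$$|\psi|\lesssim\log(1/m_0),\qquad|v|\le m_0^{-1}.$$

**(v) Partners with $|w|\le V:=m_0^{-5}$.** These contribute at most $C\lambda_0^2V^4|\mathcal B|\lesssim\varepsilon^{1.3-4000\kappa}\le\varepsilon$. They include all remaining low partners, because those satisfy $|w|\le(\lambda_0^2/m_0)^2\le V$.

**(vi) Non-thermal partners with $f(w)\le m_0^2$.** Here $\log(f(v)/f(w))\ge\log(1/m_0)$. The contribution is again $\lesssim\iint p\lesssim\varepsilon$.

**(vii) The remaining partners.** They satisfy
$$m_0^2<f(w)<1,\qquad V/2\le r:=|v-w|\le2\varepsilon^{-3}.$$
In particular $a\ge m_0^3$. For each $\sigma$ in the band there are two possibilities.

If both $f(v')$ and $f(w')$ are less than $m_0^2$, then $a'\le m_0a$, and so $a\log(1/m_0)\le2h$.

Otherwise $f(u)\ge m_0^2$ for some $u\in\{v',w'\}$. We claim that the pair $(w,u)$ is non-thermal. We have $r/2\le|w-u|\le r$ and $U(w,u)\subset B(v,2r)$. If the pair were thermal, (W) would apply with $m=m_0^2/e$. Since $m_0^2V^{1/2}=\lambda_0^{80}$, it would give $(z,v)\in\mathcal W_{\lambda_0}$, which was excluded in (iv). This proves the claim. Moreover,
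$$a\log(1/m_0)\le Am_0^{-3}f(w)f(u).$$

Combining the two possibilities,
$$r^\gamma a\log\frac1{m_0}\lesssim\mathbb E_\sigma\Big[r^\gamma h+m_0^{-3}\sum_{u\in\{v',w'\}}|w-u|^\gamma f(w)f(u)\,1_{\{(w,u)\text{ not thermal}\}}\Big].$$
Integrate first over $|v|\le m_0^{-1}$, using Lemma 4 with the roles of $v$ and $w$ exchanged, and then over $w$. The result is at most a constant times
$$D(z)+m_0^{-3}(m_0V)^{-2}\int p(z,w)\,dw\lesssim D(z).$$
Its integral in $z$ is $O(\varepsilon)$.

This proves (7.6), and hence (7.1). The proofs of Theorems 2 and 1 are complete. ∎
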